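# Regularity and Sharp Asymptotics for a Partitioning Problem with Cusps in All Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider partitions $(S_0,\dots,S_N,G)$ of $\mathbb R^n$, $n\ge2$, that minimize $\sum_\ell c_\ell P(S_\ell)$ when the volumes of $S_1,\dots,S_N$ are prescribed and $|G|\le\delta$. The weights satisfy an open condition that holds whenever $\max c_\ell<3\min c_\ell$. We prove that for small $\delta$ the constraint on $G$ is saturated. Along the triple junctions of the limiting dry cluster, $G$ is a tube of width comparable to $\sqrt\delta$ with exactly three cuspidal edges, and the chambers are $C^{1,1}$ with curvature $O(\delta^{-1/2})$. The minimal energy is $\psi(0)-2\sqrt{\mathcal W_*\delta}+o(\sqrt\delta)$, where $\mathcal W_*$ is the largest weighted $\mathcal H^{n-2}$-measure of the triple junction set of a dry minimizer. Only dry minimizers attaining $\mathcal W_*$ arise as limits. The main ingredient is a Liouville theorem for Plateau borders.

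## 1. Introduction

### 1.1. Overview

A dry foam is modelled by a partition of space into chambers of given volumes with least interfacial area. Minimizers exist [Alm], and their interfaces meet in threes along a set of codimension two [Tay, Sim3, CES]. A real foam also contains some liquid, which collects along these junctions in channels called Plateau borders. In the physics literature, a thin channel is treated as a prism over three tangent circular arcs, and its effect is described by a line tension [WH, KR].

Novack [Nov] studied a planar variational model in which the liquid is an unpenalized region $G$ of area at most $\delta$. Extending work of Brakke and Morgan [BM] on equal weights, he showed that the chambers are $C^{1,1}$ and that $G$ is bounded by circular arcs meeting in cusps. For the Dirichlet problem on a disc with equal weights, he also described all minimizers for small $\delta$. That description relies on the convexity of the chambers, which is lost under volume constraints and in higher dimensions.

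For equal weights and a fixed amount of liquid, $C^{1,1}$ regularity in $\mathbb R^n$ outside a set of dimension $n-8$ is due to Maggi, Novack and Restrepo [MNR1] and, for isoperimetric clusters, to Wellington [Wel]. Those theorems allow singular points in the free boundary between the wet and dry parts. Wellington also proves that the minimal energy converges as $\delta\to0$. Vanishing-volume limits and the wetting of singularities are the subject of [MNR2].

Here we determine the shape of the liquid at its own scale along all triple junctions, in every dimension and for a range of unequal weights. We deduce the sharp first correction to the energy and a selection principle for dry minimizers.

### 1.2. Statement of the problem

Fix $n\ge2$, $N\ge2$, $\mathbf m\in(0,\infty)^N$ and $c_0,\dots,c_N>0$. A *cluster* is a partition $\mathcal S=(S_0,\dots,S_N,G)$ of $\mathbb R^n$ into sets of locally finite perimeter. The $S_\ell$ are its *chambers*, $G$ is its *liquid*, and $\mathcal S$ is *dry* if $G=\emptyset$. With $\mathbf v(\mathcal S)=(|S_1|,\dots,|S_N|)$, set
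$$\mathcal F(\mathcal S)=\sum_{\ell=0}^Nc_\ell P(S_\ell),\qquad \psi(\delta)=\inf\{\mathcal F(\mathcal S):\mathbf v(\mathcal S)=\mathbf m,\ |G|\le\delta\}.$$
We assume throughout that
$$\frac1{c_\ell}<\sum_{i\in I}\frac1{c_i}\qquad\text{for every set $I$ of three labels and every }\ell\notin I.\tag{H}$$
This holds if $\max c_\ell<3\min c_\ell$, and it is no restriction if $N=2$.

Each triple of labels, say $\{1,2,3\}$, has two model clusters. Take three mutually tangent discs with radii $c_i$ and centres $p_i\in\mathbb R^2$. Place the incentre of the triangle $T=p_1p_2p_3$ at the origin. Let $\alpha_i$ be the angle and $W_i$ the open normal cone of $T$ at $p_i$.

- The *triple junction* $\mathbf Y$ is the dry cone with chambers $W_i\times\mathbb R^{n-2}$. Its *spine* is $\{0\}\times\mathbb R^{n-2}$.
- The *straight Plateau border* $\mathbf Y^w$ has chambers $Y_i\times\mathbb R^{n-2}$, where $Y_i=\{\operatorname{dist}(\cdot,p_i+W_i)<c_i\}$.

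The cross-section of the liquid in $\mathbf Y^w$ is the gap between the three discs. Its area is
$$A=\sqrt{c_1c_2c_3(c_1+c_2+c_3)}-\tfrac12\sum_{i=1}^3c_i^2\alpha_i .$$
For a dry minimizer $\mathcal S^0$, let $\Sigma$ be the set of points at which some tangent cone is a rotated triple junction. Let $A(x)$ be the constant of the corresponding triple, and put
$$\mathcal W(\mathcal S^0)=\int_\Sigma A\,d\mathcal H^{n-2},\qquad \mathcal W_*=\sup\{\mathcal W(\mathcal S^0):\mathcal S^0\text{ attains }\psi(0)\}.$$
We shall see that $\Sigma$ is a $C^1$ manifold of dimension $n-2$, and that the other singular points form a closed set $Z$ of dimension at most $n-3$.

### 1.3. Main results

**Theorem 1.1 (Regularity and Resolution for Small $\delta$).** *We have $0<\mathcal W_*<\infty$. For all small $\delta>0$ the infimum $\psi(\delta)$ is attained, and every minimizer satisfies $|G|=\delta$.*

*Let $\mathcal S^j$ be minimizers for $\delta_j\downarrow0$. After translations, a subsequence converges in $L^1$ to a dry minimizer $\mathcal S^0$. Each point of $\Sigma$ has a neighbourhood $U$ which, in suitable coordinates, is a product of balls $B^2_\rho\times B_\rho^{n-2}$, and in which the following holds for large $j$.*

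1. *Exactly three chambers meet $U$. Their boundaries are $C^{1,1}$ in $U$, with curvatures bounded by $C\delta_j^{-1/2}$.*
2. *The set $\partial G^j\cap U$ consists of three strips of constant mean curvature and three disjoint edges. Each edge is a $C^{1,\gamma}$ graph over $B_\rho^{n-2}$, for some $\gamma>0$. Along it, two strips meet in a cusp and continue tangentially as one dry interface.*
3. *If $x_j\in G^j$ and $x_j\to x\in U$, then $x\in\Sigma$. Every subsequential limit of $\sqrt{\mathcal W_*/\delta_j}\,(\mathcal S^j-x_j)$ is a translate of $O\mathbf Y^w$, where $O\mathbf Y$ is the tangent cone to $\mathcal S^0$ at $x$. The boundaries of the chambers converge locally in $C^1$.*

**Theorem 1.2 (Energy, Pressure and Selection).** *As $\delta\to0$,*
$$\psi(\delta)=\psi(0)-2\sqrt{\mathcal W_*\,\delta}+o(\sqrt\delta).\tag{1.1}$$
*Where a chamber $S_\ell$ of a minimizer borders only liquid, its mean curvature is a constant $H_\ell$ with $c_\ell H_\ell=(1+o(1))\sqrt{\mathcal W_*/\delta}$. Every limit in Theorem 1.1 satisfies $\mathcal W(\mathcal S^0)=\mathcal W_*$, and*
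$$\delta_j^{-1}\mathbf 1_{G^j}\,dx\ \overset{*}{\rightharpoonup}\ \mathcal W_*^{-1}A\,\mathcal H^{n-2}\llcorner\Sigma .$$

Both results rest on a classification of entire minimizers of
$$E_\lambda(\mathcal S;U)=\sum_{\ell=0}^Nc_\ell P(S_\ell;U)+\lambda|G\cap U| .$$

**Theorem 1.3 (Liouville Theorem for Plateau Borders).** *Let $\mathcal S$ minimize $E_1$ under compactly supported perturbations in $\mathbb R^n$. If $\mathcal S/R_j\to\mathbf Y$ in $L^1_{\rm loc}$ for some $R_j\to\infty$, then $\mathcal S$ is a translate of $\mathbf Y^w$.*

**Remark 1.4 (The physical case).** Let $n=3$ and $c_\ell=1$. Then $\mathcal W_*=(\sqrt3-\pi/2)L_*$, where $L_*$ is the greatest total length of the singular curves of a dry minimizer. A small amount of liquid therefore selects the dry clusters with the longest singular curves, and it spreads along those curves uniformly. The expectation that a vanishing-volume limit favours singular minimizers goes back to [KMS].

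**Remark 1.5 (Relation to earlier work).** For $n=2$ the set $Z$ is empty, and the theorems extend the resolution in [Nov, Theorem 1.8] to area constraints and unequal weights. Under (H), they confirm the saturation conjectured in [Nov, Remark 1.3] for the problem on the whole space. By saturation, (1.1) also sharpens the convergence of energies in [Wel]. To our knowledge, Theorem 1.3, the three-edge structure and (1.1) are new even for equal weights in $\mathbb R^3$. We have had access only to excerpts of [MNR2], and we claim no priority for qualitative compactness and wetting statements such as Lemmas 3.4, 3.6 and 3.7.

**Remark 1.6 (Lower strata).** We do not determine the shape of the liquid near $Z$, for example at tetrahedral points. We prove only that $Z$ carries none of the liquid in the limit.

### 1.4. Idea of proof

We first replace the constraint on $G$ by a large pressure $\lambda$. Near a triple junction, we show that the scale-invariant distance from the best cone at scale $r$ is $O((\lambda r)^{-3/4}+r^{3/4})$. The proof uses a scaling argument in the spirit of [Sim4] and the linearized junction of [Sim3]. Blow-ups at scale $1/\lambda$ then satisfy the hypothesis of Theorem 1.3.

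To prove that theorem, we establish a sharp inequality for planar slices. It makes the energy in excess of $\mathbf Y^w$ nonnegative and coercive. A Caccioppoli inequality and a second blow-up force this excess to vanish.

It follows that $\lambda^2|G|\to\mathcal W(\mathcal S^0)$. Since $|G|$ is the derivative of the minimal energy with respect to $\lambda$, the expansion follows by integration. Finally, we show that constrained minimizers almost minimize $E_\lambda$ for $\lambda=\sqrt{\mathcal W_*/\delta}$.

### 1.5. Organization of the paper

Section 2 collects auxiliary facts. Section 3 develops estimates that are uniform in the pressure, and Section 4 proves the decay estimate. Theorem 1.3 is proved in Section 5. Section 6 identifies the limit of the liquid, and Section 7 proves Theorems 1.1 and 1.2.

## 2. Notation and Preliminaries

### 2.1. Notation

We write $x=(z,y)\in\mathbb R^2\times\mathbb R^{n-2}$, and $\mathbf n=(\mathbf n_z,\mathbf n_y)$ for the outer normal of a chamber. When $n=2$ the variable $y$ is absent. Constants may depend on $n$, $N$ and the weights, and in Section 7 also on $\mathbf m$.

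Each phase is represented by the open set of points near which it has full measure. The *interface* is the complement of the union of the phases. We put $\mathbf d(\mathcal S,\mathcal S')=\sum_{\ell=0}^N|S_\ell\Delta S'_\ell|$.

For $\{i,i',k\}=\{1,2,3\}$, let $\sigma_k=c_i+c_{i'}$ be the length and $\tau_k$ the outer unit normal of the side $p_ip_{i'}$ of $T$. Let $\nu_k$ be the counterclockwise rotation of $\tau_k$ by $\pi/2$. Then
$$\sum_k\sigma_k\tau_k=\sum_k\sigma_k\nu_k=0.\tag{2.1}$$
Set $\sigma=\sum_k\sigma_k$ and $\Delta_L=\{z:z\cdot\tau_k<L\text{ for all }k\}$. A *graph over the $k$-th face* is a set of points $(t\tau_k+h(t,y)\nu_k,y)$.

A cluster is *$\eta$-close* in $U$ to a dry cluster $\mathcal C$ if every point of $U$ farther than $\eta$ from the interface of $\mathcal C$ has the same label in both. We often use the following elementary *comparison of cones*. Suppose that $b$ is small and that a cluster is $br$-close in $B_r(x)$ to both $x+O\mathbf Y$ and $x'+O'\mathbf Y$, with $O,O'\in O(n)$. Then corresponding normals of the two cones differ by at most $Cb$, and $x$ lies within $Cbr$ of the spine of the second cone.

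### 2.2. Preliminaries

A set $S$ is an *$L$-perimeter minimizer* if $P(S;B)\le P(S';B)+L|S\Delta S'|$ whenever $S\Delta S'\Subset B$. We use the standard theory of such sets [Mag, Part III]. They satisfy density estimates at scales below $c/L$. For bounded $L$ they are compact in $L^1_{\rm loc}$, and their boundaries converge locally in the Hausdorff sense. Near a regular point of the limit, the boundaries are graphs that converge in $C^1$ and are bounded in $W^{2,p}$ for every $p<\infty$.

The first lemma is the uncrossing argument of combinatorial optimization; see [ST].

**Lemma 2.1 (Uncrossing).** *Given sets $A_0,\dots,A_N$ of finite perimeter in an open set $U$, there are disjoint sets $A'_\ell\subset A_\ell$ with the same union and with $P(A'_\ell;U)\le P(A_\ell;U)$ for every $\ell$.*

*Proof.* Submodularity of perimeter, applied to $A_\ell$ and $A_m^c$, gives
$$P(A_\ell\setminus A_m;U)+P(A_m\setminus A_\ell;U)\le P(A_\ell;U)+P(A_m;U).$$
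So the overlap can be removed from one of the two sets without increasing its perimeter. Do this once for each pair. ∎

**Lemma 2.2 (Linearized junction).** *Let $H=\{(t,y):t>0\}$. Let $v_1,v_2,v_3$ be harmonic in $H$ and of class $W^{1,1}$ on bounded subsets, with averages of $|v_k|$ over $H\cap B_R$ of order $o(R^2)$. Suppose that $\sum\sigma_kv_k$ has zero trace and that*
$$\sum_k\sigma_k\nu_k\int_H\nabla v_k\cdot\nabla\phi=0\tag{2.2}$$
*for all $\phi\in C_c^\infty(\overline H)$ that are independent of $t$ for small $t$. Then $v_k=\vartheta t+\nu_k\cdot(a+\mathsf By)$ for a number $\vartheta$, a vector $a$ and a matrix $\mathsf B$.*

*Proof.* By approximation with bounded gradients, (2.2) holds for all $\phi\in C_c^\infty(\overline H)$. Hence $\sum\sigma_kv_k\nu_k$ has an even, and $\sum\sigma_kv_k$ an odd, entire harmonic extension. Both are affine by the growth assumption. By (2.1) they determine the $v_k$, which have the stated form. ∎

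We also need two facts about obstacle problems. In both, the coefficient matrices are symmetric and uniformly elliptic.

**Lemma 2.3 (Nondegeneracy).** *Let $w\ge0$ be Lipschitz, with $\operatorname{div}(a\nabla w)\ge c'>0$ in $\{w>0\}$. Then $\sup_{B_r(x)}w\ge cr^2$ whenever $x\in\overline{\{w>0\}}$ and $B_r(x)$ lies in the domain.*

*Proof.* Test with $\phi^2(w-t)^+$ and let $t\downarrow0$. This gives $\int\phi^2w\le C\int|\nabla\phi|^2w^2$. Since $w$ is a subsolution, the local maximum principle then shows that $\mu(r)=r^{-2}\sup_{B_r(x)}w$ satisfies $\mu(r/4)\le C\mu(r)^2$. If $w(x)>0$, then $\mu(4^{-k}r)\to\infty$, so $\mu(r)\ge1/C$. The general case follows by continuity. ∎

**Lemma 2.4 (Stability of a flat free boundary).** *Let $w_j\ge0$ solve $\operatorname{div}(a_j\nabla w_j)=\mathbf 1_{\{w_j>0\}}$ in $B_1$, with $a_j$ bounded in $C^{0,1/2}$. Suppose that $(a_j,w_j)$ converges uniformly to a pair $(a,w)$ depending only on $x_1$, and that $\{w>0\}=\{x_1>0\}$. Then for large $j$ the set $\partial\{w_j>0\}\cap B_{1/2}$ is a graph over $\{x_1=0\}$, uniformly bounded in $C^{1,\gamma}$ for some $\gamma>0$.*

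*Proof.* We use Caffarelli's theorem [Caf], combined with boundary Schauder estimates, in the following form. There are $\eta_0,\gamma_0>0$ such that, if $v\ge0$ solves $\Delta v=\mathbf 1_{\{v>0\}}$ and is within $\eta_0$ of a half-space solution $\frac12(x\cdot e)_+^2$ in $B_{3/4}$, then $v$ has free boundary points in $B_{1/4}$, and at each such point $\bar x$,
$$\big|v-\tfrac12((x-\bar x)\cdot\bar e)_+^2\big|\le C|x-\bar x|^{2+\gamma_0}\quad\text{for some unit vector }\bar e.$$

By Lemma 2.3, the free boundaries of the $w_j$ converge to $\{x_1=0\}$. Fix a free boundary point of $w_j$ in $B_{3/4}$. Use affine coordinates in which it is the origin and $a_j(0)=I$. Let $\Theta(r)$ be the uniform distance in $B_2$ from $w_{j,r}=r^{-2}w_j(r\,\cdot)$ to the half-space solutions. Since $a_{11}w'=x_1^+$, for small $r_0$ and then large $j$ we have $\Theta\le\eta_0/2$ on $[r_0^2,r_0]$.

Suppose that $r\le r_0$ and $\Theta(r)\le\eta_0/2$. Let $v$ solve the classical obstacle problem in $B_1$ with the boundary values of $w_{j,r}$. The two variational inequalities give $\|\nabla(v-w_{j,r})\|_2\le Cr^{1/2}$. By the interior Lipschitz bounds, $|v-w_{j,r}|\le Cr^\kappa$ in $B_{3/4}$ for some $\kappa\in(0,1)$. Lemma 2.3, applied to both functions, yields a free boundary point of $v$ within $Cr^{\kappa/2}$ of $0$. Therefore
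$$\big|w_{j,r}-\tfrac12(x\cdot\bar e)_+^2\big|\le C\big(|x|^{2+\gamma_0}+r^{\kappa/2}\big),$$
and so $\Theta(r^{1+\kappa/8})\le Cr^{\kappa'}$ for some $\kappa'>0$.

Iterating, we get $\Theta(r)\le Cr^{\kappa'/2}$ for all $r\le r_0$, uniformly in $j$ and in the point. Thus every free boundary point has a unique half-space blow-up, attained at a uniform power rate. Its direction depends Hölder continuously on the point and tends to $e_1$ as $j\to\infty$. By Lemma 2.3, the free boundary lies within $Cr^{1+\gamma}$ of the corresponding hyperplane at scale $r$. This proves the claim. ∎

## 3. Almost Minimizers and Blow-up Cones

### 3.1. Almost minimizing clusters

**Definition 3.1.** Let $\lambda>0$, $0\le\varepsilon\le\frac12$ and $0\le\Lambda\le\lambda/8$. A cluster $\mathcal S$ is a *$(\lambda,\varepsilon,\Lambda)$-minimizer* if
$$E_\lambda(\mathcal S;B)\le E_\lambda(\mathcal S';B)+\varepsilon\lambda|G\Delta G'|+\Lambda\,\mathbf d(\mathcal S,\mathcal S')\tag{3.1}$$
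whenever $\mathcal S'=\mathcal S$ outside a compact subset of a ball $B$. It is *balanced* if, for all $X\in C^1_c(\mathbb R^n;\mathbb R^n)$, the first variation
$$E_\lambda'(X)=\sum_\ell c_\ell\int_{\partial^*S_\ell}(\operatorname{div}X-\mathbf n\cdot\nabla X\,\mathbf n)+\lambda\int_G\operatorname{div}X$$
satisfies $|E'_\lambda(X)|\le\Lambda\sum_\ell\int_{\partial^*S_\ell}|X|$. A *dry $\Lambda$-minimizer* is a dry cluster that satisfies (3.1) for all dry competitors.

Dry $\Lambda$-minimizers and $(\lambda,0,\Lambda)$-minimizers are automatically balanced. The rescaled cluster $(\mathcal S-x)/r$ has parameters $(\lambda r,\varepsilon,\Lambda r)$. Filling a ball with one chamber shows that
$$E_\lambda(\mathcal S;B_r(x))\le C(1+\Lambda r)r^{n-1}.\tag{3.2}$$

For equal weights, the almost minimality of individual chambers appears in [MNR1, Wel]. We need it with the correct dependence on $\lambda$.

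**Lemma 3.2.** *Each chamber of a $(\lambda,\varepsilon,\Lambda)$-minimizer is a $(2\lambda/c_\ell)$-perimeter minimizer. There is $\theta>0$ such that no ball of radius $\theta/\lambda$ meets three chambers.*

*Proof.* Replace $S_\ell$ by a competitor $S'$ and apply Lemma 2.1. The resulting cluster differs from $\mathcal S$ only in $S_\ell\Delta S'$, so (3.1) gives the first claim.

If the second claim fails for a sequence $\theta_j\to0$, blow up at scale $\sqrt{\theta_j}/\lambda_j$. In the limit we obtain three disjoint perimeter minimizers with $0$ on each boundary. Their tangent cones $C_1,C_2,C_3$ along a common sequence are nontrivial and disjoint. By the strict maximum principle [Sim2], nested perimeter minimizers with connected boundaries that touch must coincide. Hence $C_1=C_2^c$, which leaves no room for $C_3$. ∎

### 3.2. Infiltration

The next lemma is modelled on [Leo].

**Lemma 3.3.** *Let $\mathcal S$ be a $(\lambda,\varepsilon,\Lambda)$-minimizer or a dry $\Lambda$-minimizer, and let $\Lambda r\le1$. For a set $I$ of labels, put $D=\mathbb R^n\setminus\bigcup_{i\in I}S_i$ and $\mu(s)=|D\cap B_s(x)|$. Given $a>0$, there is $\eta>0$ such that $\mu(r)\le\eta r^n$ implies the following.*

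1. *If $\#I=1$, or if $\mathcal S$ is dry and $\#I\le3$, then $\mu(r/2)=0$.*
2. *If $\#I=2$ and $\mathcal S$ is a $(\lambda,\varepsilon,\Lambda)$-minimizer, then $\mu(r/2)\le a\lambda^{-n}$. If moreover $a$ is small and $\lambda r\ge1$, then no third chamber meets $B_{r/4}(x)$.*

*Proof.* For each $i\in I$, test (3.1) by giving $D\cap B_s$ to $S_i$. Divide by $c_i$ and sum over $I$. We have
$$\sum_{i\in I}[P(S_i\cup D;B_s)-P(S_i;B_s)]=(\#I-2)P(D;B_s).$$
So for a.e. $s$,
$$\Big(\sum_{i\in I}\frac1{c_i}\Big)\Big(\sum_{\ell\notin I}c_\ell P(S_\ell;B_s)+\frac\lambda2|G\cap B_s|\Big)\le(\#I-2)P(D;B_s)+C(\mu'+\Lambda\mu).$$

In case 1 this gives $P(D;B_s)\le C(\mu'+\Lambda\mu)$; for $\#I=3$ we use (H). The isoperimetric inequality yields $\mu^{1-1/n}\le C(\mu'+\Lambda\mu)$. Since $\Lambda\mu\le\eta^{1/n}\mu^{1-1/n}$, the last term can be absorbed. If $\mu(r/2)>0$, integration gives $\mu(r)\ge cr^n$, a contradiction.

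In case 2 we obtain $\min\{\mu^{1-1/n},\lambda\mu\}\le C(\mu'+\Lambda\mu)$. If $\mu(r/2)>a\lambda^{-n}$, then $\lambda\mu\ge a^{1/n}\mu^{1-1/n}$ on $[r/2,r]$, and we reach the same contradiction. The last assertion follows from the density estimates at scale $1/\lambda$. ∎

By case 1, $L^1_{\rm loc}$ convergence of almost minimizers to a dry cone implies $o(1)$-closeness on bounded sets.

### 3.3. Monotonicity and compactness

**Lemma 3.4.** *For a balanced minimizer, $e^{C\Lambda r}r^{1-n}E_\lambda(\mathcal S;B_r(x))$ is nondecreasing in $r$, with $C$ independent of $\lambda$.*

*Let $\mathcal S^j$ be $(\lambda_j,\varepsilon_j,\Lambda_j)$-minimizers with $\varepsilon_j\to\varepsilon$ and $\Lambda_j\to\Lambda$. If $\lambda_j=1$, a subsequence converges to a $(1,\varepsilon,\Lambda)$-minimizer. If $\lambda_j\to\infty$, or if the $\mathcal S^j$ are dry $\Lambda_j$-minimizers, a subsequence converges to a dry $\Lambda$-minimizer, and the energy measures converge.*

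*Proof.* Take $x=0$ and $X=\phi(|x|/r)x$, with $\phi\ge0$ and $\phi'\le0$. Both the tangential and the full divergence of $X$ are at least $(n-1)\phi+\phi'|x|/r$. So $I(r)=\int\phi(|x|/r)\,dE_\lambda$ satisfies $(n-1)I-rI'\le C\Lambda rI$. This gives monotonicity.

Subsequential convergence to some $\mathcal S$ follows from (3.2). Given a competitor $\mathcal S'$ for $\mathcal S$, glue it to $\mathcal S^j$ along a sphere $\partial B$ on which the traces converge. For $\lambda_j=1$, lower semicontinuity gives (3.1) for $\mathcal S$. In the other cases $\mathcal S$ is dry, and for dry $\mathcal S'$ we get
$$\mathcal F(\mathcal S^j;B)+\tfrac12\lambda_j|G^j\cap B|\le\mathcal F(\mathcal S';B)+\Lambda\,\mathbf d(\mathcal S,\mathcal S')+o(1).$$
This proves minimality. The choice $\mathcal S'=\mathcal S$ proves the convergence of the energies. ∎

### 3.4. Classification of blow-up cones

By Lemmas 3.3 and 3.4, a dry $\Lambda$-minimizer has nontrivial minimizing tangent cones at each interface point. If one of them is a pair of half-spaces, we call the point *regular*. Near a regular point only two chambers occur, and by De Giorgi's theorem their interface is a $C^{1,\gamma}$ hypersurface. Define $\Sigma$ as in Section 1.2, and let $Z$ be the set of the remaining interface points.

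**Lemma 3.5.** *The set $Z$ has dimension at most $n-3$, and it is empty if $n=2$.*

*Proof.* By Federer's dimension reduction [Sim1, Appendix A], it suffices to classify the planar minimizing cones. Suppose that such a cone has $q\ge3$ sectors, with weights $w_1,\dots,w_q$ in cyclic order. By stationarity, the directions of the rays, multiplied by $w_a+w_{a+1}$, sum to zero. They are therefore the sides of a strictly convex polygon $P_1\dots P_q$ with $|P_aP_{a+1}|=w_a+w_{a+1}$.

Pull the tip of sector $a$ away from the origin, in the direction of the weighted sum of its two rays, and let its neighbours meet along the new segment. Minimality gives $|P_{a-1}P_{a+1}|\le w_{a-1}+w_{a+1}$. If $q\ge4$, then
$$|P_1P_3|+|P_2P_4|\le w_1+w_2+w_3+w_4=|P_1P_2|+|P_3P_4|,$$
which is false in a strictly convex quadrilateral. Hence $q=3$, and the cone is a triple junction. A stationary cone with two sectors is a pair of half-planes. ∎

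### 3.5. Location of the liquid

**Lemma 3.6 (Flat regions are dry).** *There is $\eta>0$ with the following property. Let a balanced $(\lambda,\varepsilon,\Lambda)$-minimizer be $br$-close in $B_r(x)$ to a pair of half-spaces whose interface contains $x$. If $b,(\lambda r)^{-1},\Lambda r\le\eta$, then in $B_{r/2}(x)$ it is dry and consists of two chambers, separated by a graph of slope at most $C(b+\Lambda r)$.*

*Proof.* Let $x=0$ and $r=1$, and let $D$ be the union of the phases other than the two chambers $S_1,S_2$. It suffices to show that $D$ misses $B_{3/4}$. Indeed, $S_1$ is then a $C\Lambda$-perimeter minimizer there, and De Giorgi's theorem and linear elliptic estimates give the graph.

Suppose that $x_j\in D^j\cap B_{3/4}$ along a sequence with $\eta\to0$, and consider $\lambda_j(\mathcal S^j-x_j)$. By Lemma 3.3, a subsequential limit consists of two complementary chambers, with $0$ on their interface. By Lemma 3.4 they minimize perimeter, and their area ratios are at most $1$. So they are half-spaces.

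By Lemma 3.2, for large $j$ the rescaled cluster near $0$ consists of $S_1=\{x_n<f_1\}$, $S_2=\{x_n>f_2\}$ and the liquid between them, with $f_1,f_2\to0$ in $C^1$. Where $w=f_2-f_1$ is positive, (3.1) shows that the outward mean curvatures satisfy $c_iH_i\ge1/4$. Hence
$$\operatorname{div}(a\nabla w)=H_1+H_2\ge c\quad\text{in }\{w>0\}.\tag{3.3}$$
Here $a$ is the average of the Hessian of $\sqrt{1+|p|^2}$ over the segment from $\nabla f_1$ to $\nabla f_2$. Since $w(0)>0$ and $w\to0$ uniformly, this contradicts Lemma 2.3. ∎

**Lemma 3.7 (Junctions are wet).** *There is $\eta>0$ with the following property. Let a $(\lambda,\varepsilon,\Lambda)$-minimizer with $\lambda^{-1},\Lambda\le\eta$ be $\eta$-close to $\mathbf Y$ in $B_3$. Then each disc $\{|z|\le1\}\times\{y\}$ with $|y|\le1$ contains a point $x$ such that $B_{\theta/\lambda}(x)\subset G$. For a dry $\Lambda$-minimizer, each such disc contains a point in the closure of three chambers, and $\Sigma\ne\emptyset$.*

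*Proof.* Otherwise the open $\theta/\lambda$-neighbourhoods of the chambers cover the disc, and by Lemma 3.2 no three of them intersect. A subordinate partition of unity maps the disc continuously into the complete graph on the labels. By Lemma 3.3, only the two adjacent chambers occur near each point where the boundary circle crosses a face of $\mathbf Y$. So the circle is mapped to a loop homotopic to the cycle $1\,2\,3$. This cycle is not contractible in the graph, a contradiction.

In the dry case, argue in the same way with sufficiently small neighbourhoods of the chambers. Almost every disc misses $Z$ by Lemma 3.5, and therefore meets $\Sigma$. ∎

**Corollary 3.8.** *Let $x'$ be an interface point of a balanced $(\lambda,\varepsilon,\Lambda)$-minimizer. Let $x$ be a nearest point of $\overline G$, and $d=|x-x'|$. Suppose that $\mathcal S$ is $bd$-close to $x+O\mathbf Y$ in $B_{2d}(x)$, with $b$, $(\lambda d)^{-1}$ and $\Lambda d$ small. Then in $B_{cd}(x')$ the interface is a dry graph over a face of this cone, of slope at most $C(b+\Lambda d)$.*

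*Proof.* If $x'$ were within $d/4$ of the spine, Lemma 3.7 at scale $d/4$ would give liquid within $d/2$ of $x'$. So $x'$ is farther than $d/4$ from the spine, and Lemma 3.6 applies. ∎

## 4. Decay Near a Triple Junction

The following computation produces the boundary condition (2.2).

**Lemma 4.1.** *Let $\zeta:\mathbb R^{n-2}\to\mathbb R^2$ be Lipschitz, and let $\mathcal U=\{(z,y):z\in\zeta(y)+\overline{\Delta_L}\}$. Let $\varphi\in C^1_c(\mathbb R^n)$ satisfy $\nabla_z\varphi=0$ on $\mathcal U$. Suppose that in $\operatorname{spt}\varphi\setminus\mathcal U$ the cluster is dry, and that its interface consists of three graphs $h_k$ over $\{t>L+\zeta(y)\cdot\tau_k\}$, starting on $\partial\mathcal U$, with $|\nabla h_k|\le1$. Let $\varphi_k(t,y)$ be the value of $\varphi$ on the $k$-th graph. Then for every unit vector $e\in\mathbb R^2$,*
$$\Big|E'_\lambda(\varphi e)-\sum_k\sigma_k(e\cdot\nu_k)\int\nabla h_k\cdot\nabla\varphi_k\Big|\le C\|\nabla\varphi\|_\infty\Big(\sum_\ell\int_{\partial^*S_\ell\cap\mathcal U}|\mathbf n_y|+\sum_k\int|\nabla h_k|^2\Big),$$
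*where all integrals are restricted to the support of $\varphi$.*

*Proof.* On $\mathcal U$ the divergence of $\varphi e$ vanishes, and its tangential divergence is $-(\mathbf n\cdot e)(\mathbf n_y\cdot\nabla_y\varphi)$. On the $k$-th graph, the tangential divergence times the area element equals
$$(e\cdot\tau_k)\partial_t\varphi_k+(e\cdot\nu_k)\nabla h_k\cdot\nabla\varphi_k+O(|\nabla\varphi||\nabla h_k|^2).$$
The integral $\int\partial_t\varphi_k=-\int\varphi(\zeta(y),y)\,dy$ does not depend on $k$. So the first terms cancel by (2.1). ∎

Let $\beta(x,r)\le1$ be the infimum of the numbers $b$ such that $\mathcal S$ is $br$-close in $B_r(x)$ to $x+O\mathbf Y$ for some $O\in O(n)$.

**Theorem 4.2 (Decay).** *There are $\eta,C>0$ with the following property. If a balanced $(\lambda,\varepsilon,\Lambda)$-minimizer with $\lambda^{-1},\Lambda\le\eta$ is $\eta$-close to $\mathbf Y$ in $B_4$, then*
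$$\beta(x,r)\le C\big[(\lambda r)^{-3/4}+r^{3/4}\big]\qquad\text{for }x\in\overline G\cap B_1,\ 0<r\le1.$$

*Proof.* Suppose that $\mathcal S^j$ violates the statement with $\eta=1/j$ and $C=j$.

*Step one:* We show that $\beta_j(x_j,r_j)\to0$ whenever $x_j\in\overline{G^j}\cap B_2$, $r_j\le1$ and $\lambda_jr_j\to\infty$.

Suppose instead that $\beta_j(x_j,r_j)\ge\eta'$ for a small $\eta'>0$. By Lemma 3.6 the points $x_j$ approach the spine, so $\beta_j(x_j,\cdot)\to0$ locally uniformly on $(0,1]$. After increasing $r_j$, we may assume that $r_j\to0$ and that $\beta_j(x_j,r)<\eta'$ for $2r_j\le r\le1$.

A subsequence of $(\mathcal S^j-x_j)/r_j$ converges to a dry $0$-minimizer $\mathcal T$. By Lemma 3.4, its density at infinity is at most that of $\mathbf Y$. By Lemma 3.3 it has only the chambers $1,2,3$, and by Lemma 3.7 it has a triple junction point. Equality holds in the monotonicity formula centred at that point. So $\mathcal T$ is a cone with that vertex, and hence a rigid copy of $\mathbf Y$. Its spine contains $0$ by Lemma 3.6. Thus $\beta_j(x_j,r_j)\to0$, a contradiction.

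*Step two:* We choose a point and a scale. For $x\in\overline{G^j}\cap B_2$ and $0<r\le2-|x|$, consider
$$\frac{\beta_j(x,r)}{(\lambda_jr)^{-3/4}+(r/(2-|x|))^{3/4}}.$$
The supremum of this quotient is finite and at least $j$. Choose $(x_j,r_j)$ attaining half of it, and put $b=\beta_j(x_j,r_j)$. Then $\lambda_jr_j\to\infty$ and $r_j/(2-|x_j|)\to0$. By step one, $b\to0$.

Rescale $B_{r_j}(x_j)$ to $B_1$, and rotate so that the cluster is $2b$-close to $\mathbf Y$ there. We now drop the index $j$. The new parameters satisfy $\lambda^{-3/4}+\Lambda=o(b)$. For each fixed $R$ and large $j$,
$$\beta(x,r)\le4b\max\{r^{3/4},r^{-3/4}\}\qquad\text{for }x\in\overline G\cap B_R,\ r\le R.$$
Set $s=b^{7/6}$. Then $\lambda s\to\infty$, $s=o(b)$ and $bs^{-3/4}\to0$.

Comparing cones over dyadic scales shows that $\mathcal S$ is $CbR^{7/4}$-close to $\mathbf Y$ in $B_R$ for $R\ge1$. It also shows that
$$\mathcal S\text{ is }C_Rbr^{1/4}\text{-close to }x+\mathbf Y\text{ in }B_r(x)\qquad\text{for }x\in\overline G\cap B_R,\ s\le r\le R.\tag{4.1}$$
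In particular, points $x,x'\in\overline G\cap B_R$ satisfy $|z|\le C_Rb$ and $|z-z'|\le\frac12\max\{s,|x-x'|\}$.

So for $s\le d\le1$, the set $\overline G\cap B_R$ is covered by $C_Rd^{2-n}$ balls of radius $d$. By (3.2), its $d$-neighbourhood has energy at most $C_Rd$. By Corollary 3.8, the interface has slope at most $C_Rbd^{-3/4}$ at distance $d$ from $G$. By Lemma 3.7, every point of the spine is a limit of liquid points. Summing over dyadic $d$, we obtain for each fixed small $L$ and large $j$
$$\sum_\ell\int_{\partial^*S_\ell\cap B_R\cap\{z\in\overline{\Delta_L}\}}|\mathbf n_y|\le C_R\,(s+bL^{1/4}).\tag{4.2}$$

*Step three:* We identify the limit. Away from the spine, the interface consists of three graphs $h_k$ with mean curvature $o(b)$. Along a subsequence, $h_k/b\to v_k$ in $C^1_{\rm loc}(H)$. The $v_k$ are harmonic, they grow at most like $R^{7/4}$, and $|\nabla v_k|\le C_Rt^{-3/4}$ in $B_R$.

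Given $y$, take points $(z_j,y_j)\in\overline{G^j}$ converging to $(0,y)$, and let $\xi$ be a limit point of $z_j/b$. By (4.1), $|v_k-\xi\cdot\nu_k|\le Cr^{1/4}$ within distance $r$ of $(0,y)$. Hence $v_k$ is continuous up to the boundary, and $v_k(0,y)=\xi\cdot\nu_k$. These equations determine $\xi=\xi(y)$, and $\xi(0)=0$. By (2.1), $\sum\sigma_kv_k$ has zero trace.

Apply Lemma 4.1 with $\zeta=0$ and $\varphi=\phi(|z|,y)$, where $\phi$ is as in Lemma 2.2. Divide by $b$, let $j\to\infty$ using (4.2), and then let $L\to0$. This gives (2.2). Therefore $v_k=\vartheta t+\nu_k\cdot\mathsf By$ and $\xi(y)=\mathsf By$.

*Step four:* Let $O_j=\exp(b\mathsf A)$, where $\mathsf A(z,y)=(\vartheta z^\perp+\mathsf By,-\mathsf B^Tz)$. The faces of $O_j\mathbf Y$ are graphs of $bv_k+O(b^2)$. So $\mathcal S$ is $o(b)$-close to $O_j\mathbf Y$ on compact sets away from the spine.

Within distance $r$ of a spine point $(0,y)$, apply (4.1) at $(z_j,y_j)$. Since $z_j=b\mathsf By+o(b)$, the cluster is $(Cbr^{1/4}+o(b))$-close to $O_j\mathbf Y$ there. As $r$ is arbitrary, $\beta(0,1)=o(b)$. This contradicts $\beta(0,1)=b$. ∎

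## 5. Proof of Theorem 1.3

### 5.1. The planar inequality

In this subsection $n=2$. A direct computation gives $E_1(\mathbf Y^w;\Delta_L)=\sigma L-A$ for large $L$.

Consider a cluster $\mathcal T$ that, outside a bounded set, consists of the chambers $1,2,3$ separated by three half-lines with directions $\tau_k$. Define
$$\mathbf e(\mathcal T)=E_1(\mathcal T;\Delta_L)-\sigma L+A\qquad(L\text{ large}).$$
This number is independent of $L$. By (2.1), it is invariant under translations.

**Lemma 5.1.** *We have $\mathbf e(\mathcal T)\ge0$, with equality only for translates of $\mathbf Y^w$.*

*Proof.* *Step one:* We reduce to bounded smooth sets. Bending the half-lines back to the rays $\mathbb R_+\tau_k$ over a long distance costs arbitrarily little. So we may assume that $\mathcal T=\mathbf Y^w$ outside a disc. By approximation and Lemma 2.1, we may also assume that its chambers are polygonal.

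For large $R$, let $Y_i^R$ be the $c_i$-neighbourhood of $p_i+(W_i\cap B_R)$. Steiner's formulas give
$$c_iP(Y_i^R)-|Y_i^R|=\pi c_i^2-|W_i\cap B_R|.$$
Outside $B_{R/2}$, replace the three unbounded chambers of $\mathcal T$ by the sets $Y_i^R$. Let $\Omega$ range over the components of the resulting bounded chambers, and let $c_\Omega$ be the weight of $\Omega$. Then
$$\mathbf e(\mathcal T)=\sum_\Omega\big(c_\Omega P(\Omega)-|\Omega|\big)+\pi R^2-\pi(c_1^2+c_2^2+c_3^2).\tag{5.1}$$
With an arbitrarily small error, we shrink the components so that they are smooth and have disjoint closures. We then fill all holes and discard their contents. This does not increase the sum, and it discards none of the three large components.

*Step two:* Let $\Omega^-=\{z\in\Omega:\operatorname{dist}(z,\partial\Omega)>c_\Omega\}$, and let $r_\Omega$ be the smaller of $c_\Omega$ and the inradius of $\Omega$. In a smooth simply connected domain, the inner parallel curve at distance $t$ has length at most $P(\Omega)-2\pi t$, for a.e. $t$ below the inradius [SzN, Har]. Integrating in $t$,
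$$c_\Omega P(\Omega)-|\Omega|\ge\pi r_\Omega^2-|\Omega^-|.\tag{5.2}$$

Let $p_*$ and $c_*$ be the centre and radius of the circle inscribed in the gap between the three discs. Descartes' circle theorem gives $1/c_*>\sum_{i=1}^31/c_i$. By (H), $c_*<c_\ell$ for every $\ell\notin\{1,2,3\}$.

Put $p_\Omega=p_i$ if $\Omega$ has label $i\in\{1,2,3\}$, and $p_\Omega=p_*$ otherwise. Then $|p_\Omega-p_{\Omega'}|\le c_\Omega+c_{\Omega'}$. For $\Omega\ne\Omega'$, points of $\Omega^-$ and $(\Omega')^-$ are farther apart than $c_\Omega+c_{\Omega'}$. Thus the translates $\Omega^--p_\Omega$ are disjoint. They lie in $\overline{B_R}$, so $\sum|\Omega^-|\le\pi R^2$.

The three large components have $r_\Omega=c_i$. By (5.2), the right side of (5.1) is therefore at least $\sum\pi r_\Omega^2$, summed over the other components. In particular $\mathbf e(\mathcal T)\ge0$.

*Step three:* If $\mathbf e(\mathcal T)=0$, then $\mathcal T$ minimizes $E_1$ under compact perturbations, and $|G|>0$ by Lemma 3.7. On every large disc it minimizes $\mathcal F$ among clusters with the same trace and no more liquid. By [Nov, Theorem 1.4], the components of the chambers are convex and $C^{1,1}$. Their boundaries consist of segments shared with other chambers and of circular arcs bordering $G$. By the first variation, the arcs of $S_\ell$ have radius $c_\ell$.

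A bounded component would contribute a fixed positive amount in step two, so there is none. Any two of the three convex chambers then touch exactly along a half-line. The rest of $\partial S_i$ is one arc of radius $c_i$, tangent to two of these half-lines. The centres of the three arcs are thus the vertices of a translate of $T$, and $\mathcal T$ is a translate of $\mathbf Y^w$. ∎

We also need a quantitative version near $\mathbf Y^w$. Fix a large $K$. Let $\Gamma_i=\partial Y_i\cap\Delta_K$, with outer normal $\omega_i$ and curvature $\kappa$. It consists of an arc $\gamma_i$ and two segments.

For small Lipschitz functions $u_i$ on $\Gamma_i$, let $Y_i[u]\subset\Delta_K$ be the region obtained by displacing $\Gamma_i$ by $u_i\omega_i$. On the segment common to $\Gamma_i$ and $\Gamma_{i'}$, we require the gap $g=-(u_i+u_{i'})$ to be nonnegative. The regions may still overlap inside $T$. Set
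$$\mathbf e[u]=\sum_ic_iP(Y_i[u];\Delta_K)+\Big|\Delta_K\setminus\bigcup_iY_i[u]\Big|-\sigma K+A,\qquad [u]^2=\sum_i\|u_i\|_{H^1}^2+\int g .$$

**Lemma 5.2.** *If $\|u\|_{W^{1,\infty}}$ is small, then $\mathbf e[u]\le C[u]^2$. If in addition*
$$\sum_i\int_{\gamma_i}u_i\,\omega_i=0,\tag{5.3}$$
*then $\mathbf e[u]\ge c[u]^2$.*

*Proof.* Let $\mathcal O$ be the area of the overlaps. Since $c_i\kappa=1$ on $\gamma_i$,
$$\mathbf e[u]=\sum_i\int_{\Gamma_i}\Big\{c_i\Big(\sqrt{(1+\kappa u_i)^2+u_i'^2}-(1+\kappa u_i)\Big)-\frac\kappa2u_i^2\Big\}+\int g+\mathcal O .\tag{5.4}$$

To bound $\mathcal O$, put $\mu=\|u'\|_2$. Let $z\in Y_i[u]\cap Y_{i'}[u]$ be at distance $s$ from the side $p_ip_{i'}$, and let $q$ be the cusp on that side. Then
$$|z-p_i|\le c_i+u_i(q)+C\mu\sqrt s,$$
and likewise for $i'$. On the other hand, $|z-p_i|+|z-p_{i'}|\ge c_i+c_{i'}+cs^2$, and $u_i(q)+u_{i'}(q)\le0$. Hence $s\le C\mu^{2/3}$, and $|z-p_i|$ differs from $c_i+u_i(q)$ by at most $C\mu^{4/3}$. So $\mathcal O\le C\mu^2$, and the upper bound follows.

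Suppose that the lower bound fails along a sequence $u^j\to0$ in $W^{1,\infty}$. Let $v$ be a weak $H^1$ limit of $u^j/[u^j]$. It has zero gap and satisfies (5.3). By (5.4) it is nonzero, and
$$\mathcal Q(v):=\sum_i\int_{\Gamma_i}(c_iv_i'^2-\kappa v_i^2)\le0 .$$

Let $a_k$ be the displacement in the direction $\nu_k$ at the $k$-th cusp. The end values of $v_i$ on $\gamma_i$ are $a_k$ and $-a_{k'}$, where $\{i,k,k'\}=\{1,2,3\}$. Since $\alpha_i<\pi$, the integral over $\gamma_i$ has a unique minimizer with these end values, and it is a linear function of $\omega_i$. Evaluating it, and using $\sum\alpha_i=\pi$, we find
$$\mathcal Q(v)\ge\sum_i\frac{(a_k^2+a_{k'}^2)\cos\alpha_i+2a_ka_{k'}}{\sin\alpha_i}=\frac{\big(\sum_ka_k\sin\alpha_k\big)^2}{\sin\alpha_1\sin\alpha_2\sin\alpha_3}.$$
By the law of sines, $\sum\sigma_ka_k=0$. So $a_k=a\cdot\nu_k$ for some $a\in\mathbb R^2$. Equality forces $v_i=a\cdot\omega_i$ on all of $\Gamma_i$, and (5.3) gives $a=0$. This contradicts $v\ne0$. ∎

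### 5.2. Entire minimizers

*Proof of Theorem 1.3.* *Step one:* We describe $\mathcal S$ at large scales. Apply Theorem 4.2 to $\mathcal S/R_j$ and let $j\to\infty$. This gives $\beta(x,r)\le Cr^{-3/4}$ for all $x\in\overline G$. Summing over dyadic scales,
$$\mathcal S\text{ is }Cr^{1/4}\text{-close to }x+\mathbf Y\text{ in }B_r(x)\qquad\text{for }x\in\overline G,\ r\ge1.$$
Hence any two liquid points satisfy
$$|z-z'|\le C(1+|y-y'|^{1/4}).\tag{5.5}$$
By Lemma 3.7, for each $y$ there is a point $(z_*(y),y)\in G$. By Lemma 3.6, where $|z-z_*(y)|\ge C$ the cluster is dry. Its interface there consists of three minimal graphs $\hat h_k$ over the faces of $\mathbf Y$, with slope at most $C|z-z_*(y)|^{-3/4}$. Fix $K$ large compared with these constants.

Consider a region $\Omega=\{y\in V,\ z\in z_0(y)+\Delta_L\}$, with $L\ge K$ and $|z_0-z_*|\le C$. Define
$$\operatorname{Exc}(\Omega)=E_1(\mathcal S;\Omega)-(\sigma L-A)|V| .$$
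Each slice of $\mathcal S$ in $\Omega$ extends, by three half-lines, to a cluster $\mathcal T_y$ as in Lemma 5.1. The coarea formula and the inequality $1-|\mathbf n_z|\ge|\mathbf n_y|^2/2$ give
$$\operatorname{Exc}(\Omega)\ge\int_V\mathbf e(\mathcal T_y)\,dy+\frac12\sum_\ell c_\ell\int_{\partial^*S_\ell\cap\Omega}|\mathbf n_y|^2\ge0 .\tag{5.6}$$
By (2.1), enlarging the triangles increases the excess by $\sum\sigma_k\int(\sqrt{1+|\nabla\hat h_k|^2}-1)$, integrated over the added parts of the graphs.

*Step two:* We introduce coordinates. Tile $\mathbb R^{n-2}$ by unit lattice cubes $Q$, and let $z_Q$ be the value of $z_*$ at the centre of $Q$. Fix a small $\eta$. Call $Q$ *good* if, in $(z_Q+\Delta_{2K})\times3Q$, only the chambers $1,2,3$ occur and their boundaries are within $\eta$ in $C^1$ of those of $a_Q+\mathbf Y^w$, for some $a_Q$ with $|a_Q-z_Q|\le C$. Otherwise call $Q$ *bad*. We claim that
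$$\operatorname{Exc}\big((z_Q+\Delta_{3K})\times5Q\big)\ge c>0\qquad\text{for every bad }Q.\tag{5.7}$$
If not, translates of $\mathcal S$ converge to a cluster with zero excess in such a box. By (5.6), Lemma 5.1 and (5.5), the limit there is a translate of $\mathbf Y^w$ of the required kind. By Lemma 3.2 the convergence is $C^1$, so the cubes are eventually good. This proves (5.7).

Let $Q$ be good and $y\in2Q$. By the implicit function theorem, there is a unique $\zeta(y)$ near $a_Q$ such that the slice in $\zeta(y)+\Delta_K$ has chambers $\zeta(y)+Y_i[u(\cdot,y)]$, with $u(\cdot,y)$ satisfying (5.3). The functions $\zeta$ and $u$ are $C^1$, and $|\nabla\zeta|+|u|+|\nabla u|\le C\eta$.

Put $\zeta=z_Q$ at the centres of the bad cubes. By (5.5), $\zeta$ then extends to a Lipschitz function on $\mathbb R^{n-2}$ with $|\nabla\zeta|+|\zeta-z_*|\le C$, where $C$ does not depend on $K$. Define
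$$h_k(t,y)=\hat h_k(K+t+\zeta(y)\cdot\tau_k,\,y)\qquad(t\ge0).$$
Set $q(y)=1$ on bad cubes, and
$$q(y)=|\nabla\zeta|^2+[u(\cdot,y)]^2+\|\nabla_yu(\cdot,y)\|_2^2$$
on good cubes. Then everywhere
$$|h_k(0,y)-\zeta(y)\cdot\nu_k|^2+|\nabla\zeta(y)|^2\le Cq(y).\tag{5.8}$$
For integers $R$, let $\Pi_R=(-R,R)^{n-2}$ and $H_R=(0,R)\times\Pi_R$, and put
$$\Omega_R=\{y\in\Pi_R,\ z\in\zeta(y)+\Delta_{K+R}\},\qquad\mathcal D(R)=\int_{\Pi_R}q+\sum_k\int_{H_R}|\nabla h_k|^2 .$$
Since $|\nabla h_k|\le C(1+t)^{-3/4}$, we have $\mathcal D(R)\le CR^{n-2}$. It suffices to prove that $\mathcal D\equiv0$.

*Step three:* We show that, for large $R$,
$$\mathcal D(R)\le C\operatorname{Exc}(\Omega_{2R}).\tag{5.9}$$
The terms $|\nabla h_k|^2$ are controlled by the last sentence of step one. The bad cubes are controlled by (5.7), and $[u]^2$ by (5.6) and Lemma 5.2.

On a good cube, the vector $(\partial_e\zeta+\partial_eu_i\,\omega_i,e)$ is tangent to $\partial S_i$ for each unit $e\in\mathbb R^{n-2}$. Hence
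$$|\partial_eu_i+\partial_e\zeta\cdot\omega_i|\le C|\mathbf n_y|+C\eta|\partial_e\zeta| .$$
Multiply by $\omega_i$, integrate over the arcs, and use the derivative of (5.3). This bounds $|\nabla\zeta|$, and then $\|\nabla_yu\|_2$, by a multiple of the $L^2$ norm of $\mathbf n_y$ on the slice. Now (5.6) gives (5.9).

*Step four:* Let $a$ be the mean of $\zeta$ on $\Pi_R$. We show that for each integer $M\ge1$ and all large $R$,
$$\mathcal D(R)\le\frac CM\mathcal D(3R)+\frac{CM^2}{R^2}\Big(\sum_k\int_{H_{3R}}|h_k-a\cdot\nu_k|^2+\int_{\Pi_{3R}}|\zeta-a|^2\Big),\tag{5.10}$$
with $C$ independent of $M$.

Translate so that $a=0$. Then $|\zeta|\le CR^{1/4}$ on $\Pi_{3R}$. Choose integers $2R\le R_1<R_2\le3R$ with
$$R_2-R_1\ge\frac R{2M},\qquad\mathcal D(R_2)-\mathcal D(R_1)\le\frac{\mathcal D(3R)}M.$$
Let $\chi(t,y)$ be a function of $\max\{t,|y|_\infty\}$ that vanishes up to $R_1+1$, equals $1$ from $R_2-1$ on, and is affine in between. Put $\chi_0(y)=\chi(0,y)$.

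We build a competitor. Outside the tube $\{z\in\chi_0\zeta+\Delta_K\}$ it is dry, with interfaces
$$(t,y)\mapsto\big((K+t+\chi\,\zeta\cdot\tau_k)\tau_k+\chi h_k\nu_k,\ y\big),\qquad t\ge0.$$
Since $|\nabla\chi||\zeta|\le CMR^{-3/4}$, these are disjoint graphs that start on the sides of the tube. Their parametrizations are uniformly bi-Lipschitz. Inside the tube we use:

- $\mathbf Y^w$ where $\chi_0=0$, and $\mathcal S$ where $\chi_0=1$;
- the regions $\chi_0\zeta+Y_i[\chi_0u]$ over the remaining good cubes;
- liquid over the remaining bad cubes.

Finally we remove the overlaps by Lemma 2.1. The result agrees with $\mathcal S$ outside a compact subset of $\Omega_{R_2}$.

We estimate its excess in $\Omega_{R_2}$. By (2.1), the three graphs contribute at most $C\sum\int|\nabla(\chi h_k)|^2$. The tube contributes nothing over $\Pi_{R_1}$. Over each bad cube outside $\Pi_{R_1}$ it contributes at most $C$, including all boundary faces. Over a good cube, the area element of a chamber exceeds the length element of its slice by at most $C(|\nabla(\chi_0\zeta)|^2+|\nabla_y(\chi_0u)|^2)$. By Lemma 5.2, such a cube contributes at most $C\int_Q(q+|\nabla\chi_0|^2|\zeta|^2)$.

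The total is bounded by the right side of (5.10). Minimality and (5.9) now give (5.10).

*Step five:* Suppose that $\mathcal D\not\equiv0$. Since $R^{3/2-n}\mathcal D(R)\to0$, there are integers $R=R_j\to\infty$ such that
$$\mathcal D(LR)\le L^{n-3/2}\mathcal D(R)\qquad\text{for all integers }L\ge1.\tag{5.11}$$
Write $\mathcal D(R)=b^2R^{n-1}$, so that $b\to0$. Define
$$v_k^j=\frac{h_k(R\,\cdot)-a\cdot\nu_k}{bR},\qquad\xi^j=\frac{\zeta(R\,\cdot)-a}{bR}.$$
By (5.8), $v^j_k(0,\cdot)-\xi^j\cdot\nu_k\to0$ in $L^2_{\rm loc}$. As $\xi^j$ has mean zero on $\Pi_1$, the $v_k^j$ are bounded in $H^1(H_L)$ for every $L$. Let $v_k$ be weak limits along a subsequence. Their traces have mean zero on $\Pi_1$, and the trace of $\sum\sigma_kv_k$ vanishes. Moreover,
$$\int_{H_L}|\nabla v_k|^2\le L^{n-3/2}.\tag{5.12}$$

At corresponding points, $\nabla h_k$ and $\nabla\hat h_k$ differ by at most $C(1+t)^{-3/4}|\nabla\zeta|$. The integral of this quantity over $H_{LR}$ is $O(bR^{n-5/4})=o(bR^{n-1})$. So the rescaled gradients of $\hat h_k$ also converge weakly to $\nabla v_k$. Since the $\hat h_k$ solve the minimal surface equation, the $v_k$ are harmonic.

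Apply Lemma 4.1 with the tube $\{z\in\zeta(y)+\overline{\Delta_K}\}$ and with $\varphi=\phi(|z-a|/R,y/R)$. By Cauchy–Schwarz, the integral of $|\mathbf n_y|$ over the relevant part of the tube is at most $CR^{(n-2)/2}\mathcal D(R)^{1/2}=CbR^{n-3/2}$. The right side of that lemma is therefore
$$O(bR^{n-5/2}+b^2R^{n-2})=o(bR^{n-2}).$$
Dividing by $bR^{n-2}$ and passing to the limit gives (2.2).

By Lemma 2.2 the $v_k$ are affine. By (5.12) they are constant, and so they vanish. Compactness of the Sobolev and trace embeddings gives $v_k^j\to0$ in $L^2(H_3)$ and $\xi^j\to0$ in $L^2(\Pi_3)$. Now (5.10) and (5.11) yield $\mathcal D(R)\le(C/M+o(1))\mathcal D(R)$, which is false for large $M$.

Hence $\mathcal D\equiv0$. All cubes are good, $u=0$, and $\zeta$ and the $h_k$ are constant. Thus $\mathcal S$ is a translate of $\mathbf Y^w$. ∎

## 6. Concentration of the Liquid

**Theorem 6.1.** *Let $\mathcal S^j$ be balanced $(\lambda_j,\varepsilon_j,\Lambda)$-minimizers, with $\lambda_j\to\infty$, that converge to $\mathcal S^0$. Then $Z$ is closed and $\Sigma$ is a $C^{1,3/4}$ manifold of dimension $n-2$. At each $x\in\Sigma$ the tangent cone $O_x\mathbf Y$ is unique. If also $\varepsilon_j\to0$, then the following hold.*

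1. *If $x_j\in G^j$ and $x_j\to x\in\Sigma$, then every subsequential limit of $\lambda_j(\mathcal S^j-x_j)$ is a translate of $O_x\mathbf Y^w$.*
2. *As Radon measures on $\mathbb R^n$, $\lambda_j^2\mathbf 1_{G^j}\,dx\overset*\rightharpoonup A\,\mathcal H^{n-2}\llcorner\Sigma$.*

*Proof.* *Step one:* Let $0\in\Sigma$ have tangent cone $\mathbf Y$. After a fixed rescaling, Theorem 4.2 applies to $\mathcal S^j$ for large $j$. Sum its estimate over dyadic scales. Given $\eta>0$, we find $\rho>0$ such that, for large $j$,
$$\mathcal S^j\text{ is }\big(\eta+C(\lambda_jr)^{-3/4}\big)r\text{-close to }x+\mathbf Y\text{ in }B_r(x)\tag{6.1}$$
whenever $x\in\overline{G^j}\cap B_{4\rho}$ and $\lambda_j^{-1}\le r\le16\rho$.

Fix a small $\eta$, and let $U=B_\rho^2\times B_\rho^{n-2}$. By the comparison of cones, liquid points in $U$ satisfy $|z|<\rho/2$ and
$$|z-z'|\le|y-y'|+C/\lambda_j .\tag{6.2}$$
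In particular $\lambda_j^2|G^j\cap U|\le C$.

By Lemma 3.7, each slice of $U$ meets $G^j$. So a subsequence of $G^j\cap U$ converges to the graph of a Lipschitz function $z=f(y)$. At points of this graph, $\mathcal S^0$ satisfies $\beta(x,r)\le Cr^{3/4}$. These points therefore lie in $\Sigma$, and they have unique tangent cones that vary in $C^{0,3/4}$. The spines of these cones are tangent to the graph, so $f\in C^{1,3/4}$.

Conversely, $\Sigma\cap U$ lies in the graph by Lemma 3.7. All other interface points in $U$ are regular, by Corollary 3.8. Thus $Z\cap U=\emptyset$, and $Z$ is closed.

*Step two:* Let $\varepsilon_j\to0$. A limit as in item 1 minimizes $E_1$, by Lemma 3.4. Since $\eta$ in (6.1) is arbitrary, its blow-down is $O_x\mathbf Y$. Theorem 1.3 proves item 1.

By item 1 and (6.2), the average of $\lambda_j^2\mathcal H^2(G^j\cap(B^2_\rho\times\{y'\}))$ over $|y'-y|<1/\lambda_j$ converges boundedly to $A\,Jf(y)$, where $Jf$ is the area factor of the graph. By Fubini's theorem, item 2 holds in $U$. Near all other points outside $Z$ there is eventually no liquid, by Lemmas 3.3 and 3.6. So item 2 holds in $\mathbb R^n\setminus Z$.

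*Step three:* We claim that every balanced minimizer satisfies
$$\lambda^2|G\cap B_r(x)|\le Cr^{n-2}\qquad\text{whenever }\Lambda r\le1.\tag{6.3}$$
Let $M(L)$ be the supremum of $\lambda^2|G\cap B_1|$ over all balanced minimizers with $\Lambda\le1$ and $\lambda\le L$. It is finite. By scaling, we must show that it is bounded in $L$.

Otherwise, there are $L_j$ and minimizers with $\lambda_j\le L_j$ such that
$$\lambda_j^2|G^j\cap B_1|\ge M(L_j)/2\to\infty.$$
Then $\lambda_j\to\infty$, and we may pass to a dry limit. By step one and Lemma 3.5, its set $Z\cap\overline{B_1}$ is covered by finitely many open balls with radii $r_i\le1$ and $\sum r_i^{n-2}\le1/4$. By scaling, these balls contribute at most $M(L_j)/4$. The rest of $\overline{B_1}$ contributes a bounded amount, by step one and Lemma 3.6. This contradiction proves (6.3).

By (6.3), the measures in item 2 are locally bounded. Since $\mathcal H^{n-2}(Z)=0$, their limits give no mass to $Z$. This completes the proof. ∎

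## 7. Resolution for Small $\delta$

### 7.1. Existence of minimizers at fixed pressure

In this section $\mathbb R^n\setminus S_0$ has finite volume, and $|\mathbf v-\mathbf m|$ denotes the $\ell^1$ norm.

We first construct volume-fixing variations with uniform bounds. Suppose that $\mathcal F(\mathcal S)\le\psi(0)+1$ and that $\mathbf v(\mathcal S)$ is close to $\mathbf m$. For an even mollifier $\phi$, put $X_k=-\nabla(\phi*\phi*\mathbf 1_{S_k})$ for $1\le k\le N$. If $f=\sum a_k\mathbf 1_{S_k}$ with $\sum a_k^2=1$, then
$$\sum_{k,\ell}a_ka_\ell\int_{S_\ell}\operatorname{div}X_k=\|\nabla(\phi*f)\|_2^2 .$$
For a fixed small mollification scale, the perimeter bound gives $\|\phi*f\|_2\ge c$. Nash's inequality $\|g\|_2^{1+2/n}\le C\|g\|_1^{2/n}\|\nabla g\|_2$ then shows that the matrix $(\int_{S_\ell}\operatorname{div}X_k)$ is uniformly invertible.

The $X_k$ are uniformly bounded in $C^2$. So the diffeomorphisms $\mathrm{id}+\sum s_kX_k$ restore the volumes $\mathbf m$, while changing the perimeters and $|G|$ by factors $1+O(|\mathbf v-\mathbf m|)$.

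For $0\le\varepsilon\le\frac12$ and $\lambda\delta\le1$, let
$$J_\varepsilon=E_\lambda+\varepsilon\lambda\big||G|-\delta\big|.$$
Its infimum under the constraint $\mathbf v=\mathbf m$ is at most $\psi(0)+1$. Hence there is $\Lambda_0$, independent of $\lambda$, $\delta$ and $\varepsilon$, such that every cluster satisfies
$$\inf_{\mathbf v=\mathbf m}J_\varepsilon\le J_\varepsilon(\mathcal S)+\Lambda_0|\mathbf v(\mathcal S)-\mathbf m| .\tag{7.1}$$
Indeed, for large $\Lambda_0$ this is trivial unless $J_\varepsilon(\mathcal S)\le\psi(0)+1$ and $\mathbf v(\mathcal S)$ is close to $\mathbf m$. In that case the variations above apply. In the same way, minimizers for $\psi(0)$ are dry $\Lambda_0$-minimizers. From now on $\Lambda=2\Lambda_0$ and $\lambda\ge8\Lambda$.

We use a penalization in the style of [CL]. An *$\varepsilon$-regularization* of a cluster $\mathcal S'$ is a minimizer of
$$\mathcal S\mapsto E_\lambda(\mathcal S)+\varepsilon\lambda|G\Delta G'|+\Lambda\,\mathbf d(\mathcal S,\mathcal S').$$
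It exists by $L^1_{\rm loc}$ compactness and lower semicontinuity. By the triangle inequality, it is a $(\lambda,\varepsilon,\Lambda)$-minimizer.

For an almost minimizer, Lemma 3.3 with $I=\{0\}$ shows that $\mathbb R^n\setminus S_0$ is covered by unit balls, whose number is bounded in terms of its volume. Triple these balls, and translate the components of their union disjointly into one ball of bounded radius. We call this operation *packing*. It preserves energy and volumes.

**Lemma 7.1.** *The functional $J_\varepsilon$ has a minimizer under the constraint $\mathbf v=\mathbf m$. Every such minimizer is a $(\lambda,\varepsilon,\Lambda)$-minimizer and satisfies $\operatorname{diam}(\mathbb R^n\setminus S_0)\le C$.*

*Proof.* By (7.1), these minimizers are exactly the free minimizers of $J_\varepsilon+\Lambda|\mathbf v-\mathbf m|$. This gives (3.1). Neither $\varepsilon$-regularization nor packing increases the free functional. So it has a uniformly bounded minimizing sequence, and hence a minimizer.

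For the diameter bound, it suffices to show that $\mathbb R^n\setminus S_0$ is connected. Suppose that it splits into two disjoint nonempty compact sets. Move them rigidly into two externally tangent balls, so that both contain the point of tangency. This gives another minimizer. At that point, the tangent cone of each piece is a nontrivial minimizing cone contained in a half-space, so it equals that half-space. Then $S_0$ has density zero at one of its boundary points. This contradicts Lemma 3.2. ∎

**Lemma 7.2.** *Every minimizer for $\psi(0)$ has $\Sigma\neq\emptyset$.*

*Proof.* Otherwise the singular set is the compact set $Z$. As $\mathcal H^{n-2}(Z)=0$, the set $\mathbb R^n\setminus Z$ is simply connected. So each component of the regular interface bounds a bounded open set in it. By (3.2) and a cutoff near $Z$, that set has constant distributional mean curvature. A set of finite perimeter and finite volume with this property is a finite union of balls [DM]. The mean curvatures are bounded, so the whole interface is a finite union of spheres.

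Two of these spheres can meet only in $Z$, and hence only tangentially. At a point of tangency, every tangent cone has its interface in a hyperplane. Such a point would be regular, which is absurd. So the spheres are disjoint.

There are at least two spheres, since $N\ge2$. Translate an innermost ball until it first touches another sphere. This produces a minimizer with a point of tangency, which is again absurd. ∎

### 7.2. The energy expansion

Let $\Psi(\lambda)=\min\{E_\lambda(\mathcal S):\mathbf v(\mathcal S)=\mathbf m\}$.

**Lemma 7.3.** *The supremum $\mathcal W_*$ is attained, positive and finite. As $\lambda\to\infty$,*
$$\Psi(\lambda)=\psi(0)-\frac{\mathcal W_*+o(1)}\lambda.$$
*Moreover, (1.1) holds.*

*Proof.* Choose minimizers $\mathcal S_\lambda$ for $\Psi(\lambda)$. We have $\Psi\le\psi(0)$. By Lemma 7.1 and lower semicontinuity, translates of $\mathcal S_\lambda$ subconverge to dry minimizers, and $\Psi(\lambda)\to\psi(0)$.

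The function $\Psi$ is concave, with supergradient $|G_\lambda|$. Therefore
$$\psi(0)-\Psi(\lambda)=\int_\lambda^\infty|G_t|\,dt .$$
By Theorem 6.1, $\overline{\mathcal W}:=\limsup\lambda^2|G_\lambda|$ is finite and equals $\mathcal W(\mathcal S^0)$ for some dry minimizer $\mathcal S^0$. It is positive by Lemma 7.2. Thus
$$\psi(0)-\Psi(\lambda)\le(\overline{\mathcal W}+o(1))/\lambda .$$

Now let $\mathcal T$ be any dry minimizer. Let $\tilde{\mathcal S}_\lambda$ be a $0$-regularization of $\mathcal T$, with minimal value $\tilde\Psi(\lambda)$. By (7.1),
$$\Psi(\lambda)+\Lambda_0\,\mathbf d(\tilde{\mathcal S}_\lambda,\mathcal T)\le\tilde\Psi(\lambda)\le\psi(0).$$
So $\tilde{\mathcal S}_\lambda\to\mathcal T$, and Theorem 6.1 gives $\liminf\lambda^2|\tilde G_\lambda|\ge\mathcal W(\mathcal T)$. Since $\tilde\Psi$ is also concave, with supergradient $|\tilde G_\lambda|$, integration yields
$$\liminf\lambda\big(\psi(0)-\Psi(\lambda)\big)\ge\liminf\lambda\big(\psi(0)-\tilde\Psi(\lambda)\big)\ge\mathcal W(\mathcal T).$$
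Hence $\overline{\mathcal W}=\mathcal W_*$, and the expansion of $\Psi$ follows. By concavity it can be differentiated, so $\lambda^2|G_\lambda|\to\mathcal W_*$.

Let $\lambda=\sqrt{\mathcal W_*/\delta}$. The inequality $\psi(\delta)\ge\Psi(\lambda)-\lambda\delta$ is the lower bound in (1.1). For fixed $t>1$ and small $\delta$, we have $|G_{t\lambda}|\le\delta$. Hence
$$\psi(\delta)\le\mathcal F(\mathcal S_{t\lambda})=\psi(0)-\frac{2\mathcal W_*+o(1)}{t\lambda}.$$
Letting $t\downarrow1$ gives the upper bound. ∎

### 7.3. The constraint on the liquid

The function $\psi$ is not known to be convex, so a constrained minimizer need not minimize any $E_\lambda$. The following lemma is a sufficient substitute.

**Lemma 7.4.** *Let $\varepsilon>0$ and $\lambda=\sqrt{\mathcal W_*/\delta}$. If $\delta$ is small enough, then every cluster $\mathcal S'$ with volumes $\mathbf m$ satisfies*
$$\psi(\delta)+\lambda\delta\le J_\varepsilon(\mathcal S').\tag{7.2}$$

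*Proof.* Suppose that (7.2) fails along a sequence $\delta\to0$. By Lemma 7.3, $\psi(\delta)+\lambda\delta=\Psi(\lambda)+o(1/\lambda)$. Hence
$$E_\lambda(\mathcal S')\le\Psi(\lambda)+o(1/\lambda),\qquad\big||G'|-\delta\big|=o(\lambda^{-2}).\tag{7.3}$$

*Step one:* We find a vector field that changes $|G'|$ efficiently. Let $\tilde{\mathcal S}$ be a $\frac12$-regularization of $\mathcal S'$. By (7.1) and (7.3),
$$|\tilde G\Delta G'|=o(\lambda^{-2}),\qquad\mathbf d(\tilde{\mathcal S},\mathcal S')\to0.$$
After packing, $\tilde{\mathcal S}$ subconverges to a dry minimizer, which has a triple junction point by Lemma 7.2. Near that point, the packed cluster is a translate of $\tilde{\mathcal S}$. So Lemma 3.7 applies to $\tilde{\mathcal S}$ at a fixed scale.

For any fixed $L$, this yields points $x_a$, comparable in number to $\lambda^{n-2}$, such that $B_{\theta/\lambda}(x_a)\subset\tilde G$ and the balls $B_{L/\lambda}(x_a)$ are disjoint. Let $V$ be the union of the larger balls. Then $|V|\le C\lambda^{-2}$.

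Let $\phi_r$ be the standard radial mollifier supported in $B_r$. Let $X_0$ be the radial field supported in $B_L$ with $\operatorname{div}X_0=\phi_\theta-\phi_L$, and set
$$X=\sum_a\lambda^{-1}X_0(\lambda(\cdot-x_a)).$$
By (3.2), each ball contributes at least $\lambda^{-n}(1-C/L)$ to $\int_{\tilde G}\operatorname{div}X$. Fixing $L$ large, we get
$$|\nabla X|\le C\mathbf 1_V,\qquad\int_{G'}\operatorname{div}X\ge c\lambda^{-2}.$$
Finally, give $V$ to the chamber $S_0'$ and use (7.1) and (7.3). This shows that $E_\lambda(\mathcal S';V)\le C/\lambda$.

*Step two:* Let $X_k$ be the volume-fixing fields of $\mathcal S'$. For $|t|\le t_0$, with $t_0$ independent of $\delta$, the implicit function theorem gives diffeomorphisms
$$\Phi_t=\mathrm{id}+tX+\sum_ks_k(t)X_k$$
that preserve $\mathbf v(\mathcal S')$. Here $s(0)=0$ and $|s'|+|s''|\le C\lambda^{-2}$.

Set $f(t)=\lambda E_\lambda(\Phi_t\mathcal S')$ and $g(t)=\lambda^2|\Phi_tG'|$. The first two $t$-derivatives of $\nabla\Phi_t$ are bounded by $C(\mathbf 1_V+\lambda^{-2})$. By step one, $|f''|+|g''|\le C$ and $g'(0)\ge c$. By (7.3), $f\ge f(0)-o(1)$ on $[-t_0,t_0]$, and therefore $f'(0)=o(1)$.

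We can solve $g(t)=\lambda^2\delta$ with $|t|\le C\lambda^2\big||G'|-\delta\big|=o(1)$. For this $t$,
$$\psi(\delta)+\lambda\delta\le f(t)/\lambda\le E_\lambda(\mathcal S')+o(1)\,\lambda\big||G'|-\delta\big| .$$
So (7.2) holds for small $\delta$ along the sequence, a contradiction. ∎

### 7.4. Proofs of Theorems 1.1 and 1.2

*Step one: existence and saturation.* Let $\lambda=\sqrt{\mathcal W_*/\delta}$. By Lemma 7.4, (7.2) holds with some $\varepsilon=\varepsilon(\delta)>0$ that tends to $0$ with $\delta$.

Applied to a minimizing sequence for $\psi(\delta)$, (7.2) forces $|G|\to\delta$. So both $J_\varepsilon$ and $J_{2\varepsilon}$ have infimum $\psi(\delta)+\lambda\delta$. By Lemma 7.1, $J_{2\varepsilon}$ has a minimizer. By (7.2), this minimizer has $|G|=\delta$ and attains $\psi(\delta)$.

Likewise, every minimizer $\mathcal S$ for $\psi(\delta)$ has $|G|=\delta$ and minimizes $J_\varepsilon$. It is therefore a $(\lambda,\varepsilon,\Lambda)$-minimizer of bounded diameter.

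*Step two: pressure and selection.* Such an $\mathcal S$ freely minimizes $J_\varepsilon+\Lambda|\mathbf v-\mathbf m|$. Hence
$$|E_\lambda'(X)|\le\varepsilon\lambda\Big|\int_G\operatorname{div}X\Big|+\Lambda\sum_{\ell\ge1}\Big|\int_{S_\ell}\operatorname{div}X\Big| .$$
By the Hahn–Banach theorem, there are $\lambda_\delta$ and $\pi_\ell$, with $|\lambda_\delta-\lambda|\le\varepsilon\lambda$, $|\pi_\ell|\le\Lambda$ and $\pi_0=0$, such that
$$E'_{\lambda_\delta}(X)=\sum_\ell\pi_\ell\int_{S_\ell}\operatorname{div}X .\tag{7.4}$$
Thus $\mathcal S$ is a balanced $(\lambda_\delta,3\varepsilon,\Lambda)$-minimizer. Also $c_\ell H_\ell=\lambda_\delta+\pi_\ell$ wherever $S_\ell$ borders only liquid.

By the diameter bound, translates of any sequence $\mathcal S^j$ subconverge in $L^1$ to a dry minimizer $\mathcal S^0$, and Theorem 6.1 applies. Since $\lambda_\delta^2\delta\to\mathcal W_*$, we obtain $\mathcal W(\mathcal S^0)=\mathcal W_*$ and the stated limit of $\delta_j^{-1}\mathbf 1_{G^j}$. Together with Lemma 7.3, this proves Theorem 1.2. It also proves item 3 of Theorem 1.1, with $U$ as in the proof of Theorem 6.1.

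*Step three: the cuspidal edges.* Fix a large $L$. At points of $U$ farther than $L/\lambda$ from $G^j$, we apply (6.1), Corollary 3.8 and Schauder estimates. There the interface is a smooth dry hypersurface between two of the three chambers, with curvature at most $C\lambda$.

For the remaining points, it suffices to argue along an arbitrary convergent sequence of blow-ups as in item 3. No fourth chamber occurs on bounded sets, by the density estimates. Near the curved faces of the limit, the boundaries have constant mean curvature and converge smoothly. Near the flat faces there is no liquid, by (3.3) and Lemma 2.3, and the convergence is again smooth.

Near an edge of the limit, two chambers, say $S_1$ and $S_2$, are bounded by graphs $f_1\le f_2$ over the common tangent plane. These graphs are bounded in $W^{2,p}$ for all $p$. Let $w=f_2-f_1$.

On $\{w>0\}$, the rescaled mean curvatures $H_i$ are constants that tend to $1/c_i$. Almost everywhere on $\{w=0\}$ we have $H_1+H_2=0$. Testing (7.4) with vertical fields shows that $c_1H_1-c_2H_2$ is constant. So the $H_i$ are constant on $\{w=0\}$ as well. As in (3.3),
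$$\operatorname{div}(a\nabla w)=\kappa_j\mathbf 1_{\{w>0\}},\qquad\kappa_j\to\frac1{c_1}+\frac1{c_2},$$
with $a$ bounded in $C^{0,1/2}$. The limit of $(a,w)$ depends on one variable only. By Lemma 2.4, $\partial\{w>0\}$ is a uniformly $C^{1,\gamma}$ graph that converges to the straight edge. Along it $\nabla w=0$, so the two sheets meet tangentially.

By (6.2), each slice of $G^j\cap U$ lies in a bounded part of one blow-up. The local edges therefore join up into exactly three graphs over $B^{n-2}_\rho$. This proves item 2.

Finally, each derivative $\partial_ef_i$ solves a uniformly elliptic equation in divergence form with Hölder coefficients. Its right side is $\pm\partial_eH_i$, where $H_i$ is constant on each side of a $C^{1,\gamma}$ hypersurface. Solutions of such equations satisfy interior Lipschitz estimates [LV, Theorem 1.1]. So the $f_i$ are uniformly $C^{1,1}$, and scaling back proves item 1. ∎

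## References

[Alm] F. J. Almgren, *Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints*, Mem. Amer. Math. Soc. 4 (1976), no. 165.

[BM] K. Brakke, F. Morgan, *Instability of the wet X soap film*, J. Geom. Anal. 8 (1998).

[Caf] L. A. Caffarelli, *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).

[CES] M. Colombo, N. Edelen, L. Spolaor, *The singular set of minimal surfaces near polyhedral cones*, J. Differential Geom. 120 (2022).

[CL] M. Cicalese, G. P. Leonardi, *A selection principle for the sharp quantitative isoperimetric inequality*, Arch. Ration. Mech. Anal. 206 (2012).

[DM] M. G. Delgadino, F. Maggi, *Alexandrov's theorem revisited*, Anal. PDE 12 (2019).

[Har] P. Hartman, *Geodesic parallel coordinates in the large*, Amer. J. Math. 86 (1964).

[KMS] D. King, F. Maggi, S. Stuvard, *Plateau's problem as a singular limit of capillarity problems*, Comm. Pure Appl. Math. 75 (2022).

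[KR] V. V. Krotov, A. I. Rusanov, *Line tension and capillary pressure in foams*, Mendeleev Commun. (1998).

[Leo] G. P. Leonardi, *Infiltrations in immiscible fluids systems*, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001).

[LV] Y. Y. Li, M. Vogelius, *Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients*, Arch. Ration. Mech. Anal. 153 (2000).

[Mag] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

[MNR1] F. Maggi, M. Novack, D. Restrepo, *Plateau borders in soap films and Gauss' capillarity theory*, arXiv:2310.20169.

[MNR2] F. Maggi, M. Novack, D. Restrepo, *Wetting theorems in capillarity theory*, arXiv:2610.19116.

[Nov] M. Novack, *Regularity for minimizers of a planar partitioning problem with cusps*, arXiv:2305.11865.

[Sim1] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.

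[Sim2] L. Simon, *A strict maximum principle for area minimizing hypersurfaces*, J. Differential Geom. 26 (1987).

[Sim3] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).

[Sim4] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).

[ST] Z. Svitkina, É. Tardos, *Min-max multiway cut*, APPROX–RANDOM 2004, Lecture Notes in Comput. Sci. 3122.

[SzN] B. Sz.-Nagy, *Über Parallelmengen nichtkonvexer ebener Bereiche*, Acta Sci. Math. (Szeged) 20 (1959).

[Tay] J. E. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).

[Wel] J. Wellington, *Isoperimetric clusters with a liquid phase*, arXiv:2609.32145.

[WH] D. Weaire, S. Hutzler, *The Physics of Foams*, Oxford University Press, 1999.
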